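# Locally convex curves in spheres of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the integral homology of the space of locally convex curves in $S^n$ with prescribed end frames, for every $n$, and classify these spaces up to homeomorphism. For even $n$ we determine every Postnikov section of the space of closed curves: it is that of an explicit complex projective variety, the variety of theta characteristics on the curve $y^{n+1}=x^K$ with $K$ large. For odd $n$ we obtain the homotopy type from the case $n-1$ by an explicit gluing. The wedge decomposition known for $n=2,3$ fails for every $n\ge4$.

## 1. Introduction

Throughout, $n\ge2$, $N=n+1$ and $m=\lfloor n/2\rfloor$. A curve $\gamma$ in $S^n$ or $\mathbb R^N$ is *locally convex* if $\det(\gamma,\gamma',\dots,\gamma^{(n)})>0$. Its Frenet frame, lifted to $\mathrm{Spin}_N$, is a path $\Gamma$ with
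$$\Gamma^{-1}\Gamma'=\sum_{j=1}^n\kappa_j\mathfrak a_j,\qquad \kappa_j>0,\quad \mathfrak a_j=E_{j+1,j}-E_{j,j+1}.$$
Let $\mathcal L_n(z)$ be the space of such paths from $1$ to $z$. Based closed curves form the space $\mathcal L_n(I)=\mathcal L_n(1)\sqcup\mathcal L_n(-1)$. Let $Q_N\subset\mathrm{Spin}_N$ be the preimage of the diagonal matrices. Its centre is the centre of $\mathrm{Spin}_N$.

### Previous results

- Little [Li] and M. Shapiro [Sh] found the connected components. The globally convex curves form a contractible component [An].
- Saldanha and B. Shapiro [SS] showed that every $\mathcal L_n(z)$ is homeomorphic to $\mathcal L_n(q)$ for an explicit $q\in Q_N$. They asked for the number of homeomorphism types (their Problem 1), and singled out the homotopy type of the space of closed curves as the most interesting problem.
- Saldanha [Sa] solved the case $n=2$, and Alves, Goulart and Saldanha [AGS] the case $n=3$. In both cases each space is a wedge of $\Omega\mathrm{Spin}_N$ with spheres.
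- Goulart and Saldanha [GS2] proved that all components are simply connected, and that $\mathcal L_n(q)\simeq\Omega\mathrm{Spin}_N$ for non-central $q\in Q_N$. They conjectured that this equivalence fails for every central $q$.

The case of central $z$ and $n\ge4$, which includes closed curves, remained open.

### New results

Let $c_N$ be the final lifted frame of the convex curve $(\cos^{n-k}t\,\sin^kt)_{0\le k\le n}$, $0\le t\le\pi$. It is central. For even $n$ it equals $(-1)^{m(m+1)/2}$, and for odd $n$ it lies over $-I$.

Introduce commuting variables, each with a degree and a *class* in the centre of $\mathrm{Spin}_N$:

| variable | degree | class |
|---|---|---|
| $X_j$, for $1\le j\le m$ | $4j-2$ | $(-1)^j$ |
| $Y$, only for odd $n$ | $n-1$ | $u=(-1)^{m(m+1)/2}c_N$ |

In a monomial, degrees add and classes multiply.

**Theorem A.** *For every $n\ge2$ and every central $z$, there is an isomorphism of graded groups*
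$$H_*(\mathcal L_n(z);\mathbb Z)\cong H_*(\Omega\mathrm{Spin}_N;\mathbb Z)\oplus\mathbb Z\{\text{monomials of class }zc_N^{-1}\}.$$
*Hence $\mathcal L_n(z)$ is homotopy equivalent to a CW complex with only even cells.*

For example, the Poincaré series of $\mathcal L_4(-1)$ and $\mathcal L_4(1)$ are
$$\frac{2+t^2}{(1-t^4)(1-t^6)}\qquad\text{and}\qquad\frac{1+2t^2}{(1-t^4)(1-t^6)}.$$

**Corollary B.** *The Goulart–Saldanha conjecture holds. The number of homeomorphism types among the spaces $\mathcal L_n(z)$, $z\in\mathrm{Spin}_N$, is $3$ for even $n$, $4$ for $n=3$, and $5$ for odd $n\ge5$. With end frames in $\mathrm{SO}_N$, the number is $2$ for even $n$ and $3$ for odd $n$.*

For even $n$ and a positive integer $K$ coprime to $N$, put $x=t^N$ and $y=t^K$. Let $\Theta_{N,K}$ be the set of $\mathbb C[[x]]$-lattices $\Lambda\subset\mathbb C((t))$ such that
$$y\Lambda\subset\Lambda,\qquad \Lambda=\Lambda^\perp\ \text{ for the pairing }\operatorname{Res}_{t=0}(fg\,dx).$$
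This is a projective variety.

**Theorem C.** *Let $n$ be even. For every $k$ and all sufficiently large $K$ coprime to $N$, there is a $k$-connected map $\Theta_{N,K}\to\mathcal L_n(I)$.*

The next statement uses the subspace $\mathcal Y_{n-1}(q)\subset\mathcal L_{n-1}(q)$ recalled in (F3) below. It is homotopy equivalent to $\Omega\mathrm{Spin}_n$.

**Theorem D.** *Let $n$ be odd and $z$ central. For each $r\ge0$ such that $z_r=zu^{-r-1}$ equals $\pm1$, attach $\mathcal L_{n-1}(z_r)\times D^{r(n-1)}$ to $\Omega\mathrm{Spin}_N$ along*
$$\big(\mathcal L_{n-1}(z_r)\times\partial D^{r(n-1)}\big)\cup\big(\mathcal Y_{n-1}(z_r)\times D^{r(n-1)}\big).$$
*The attaching map is the first projection followed by the Frenet map to $\Omega\mathrm{Spin}_n\subset\Omega\mathrm{Spin}_N$. The resulting homotopy pushout is homotopy equivalent to $\mathcal L_n(z)$.*

**Theorem E.** *For $n\ge4$, the non-convex component of $\mathcal L_n(c_N)$ is not homotopy equivalent to $\Omega\mathrm{Spin}_N\vee Z$ for any space $Z$.*

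Theorem C determines every Postnikov section, but we give no explicit bound for $K$ in terms of $k$.

Sections 2–4 prove A, B and D by induction on dimension, using intersections with a hyperplane. Sections 5–7 prove C and E by applying wild nonabelian Hodge theory to real polygons.

## 2. A semigroup of curves

### Quoted facts

**(F1)** [SS, BST] The spaces $\mathcal L_n(z)$ are Hilbert manifolds, topologized by $\kappa_j-1/\kappa_j\in L^2$. Homotopy equivalent ones are homeomorphic. Requiring the $\kappa_j$ to be $C^k$, or $C^k$ and periodic, does not change the homotopy type.

**(F2)** [An, Sh, GS0, GS1] Let $\mathcal U\subset\mathrm{Spin}_N$ be the set where all leading principal minors are nonzero. It has one component $\mathcal U_q\ni q$ for each $q\in Q_N$. Lower triangular matrices with positive diagonal act on $\mathrm{Spin}_N$ by multiplication followed by Gram–Schmidt. This action multiplies each $\kappa_j$ by a positive function. The unitriangular subgroup $\mathrm{Lo}$ acts simply transitively on each $\mathcal U_q$.

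There is a lift $\eta$ of a signed antidiagonal matrix, with $\eta^2=c_N$, having the following properties. The points $q\eta^{\pm1}$ are fixed by $\mathrm{Lo}$. A locally convex arc starting at $\eta^{-1}$ immediately enters $\mathcal U_1$. The arcs that then stay in $\mathcal U_1$, called strictly convex, form an open set, and those with a given endpoint form a nonempty contractible space. The same holds for arcs arriving at $q\eta$ through $\mathcal U_q$.

**(F3)** [GS2, Theorems 2 and 3] Let $\mu_j$ be the lower left $j\times j$ minor of the frame, with $\mu_0=\mu_N=1$. For $q\in Q_N$, let $\mathcal Y_n(q)\subset\mathcal L_n(q)$ consist of the curves along which some product $\mu_{j-1}\mu_{j+1}$ changes sign. Then:

- the Frenet map $\mathcal Y_n(q)\to\Omega\mathrm{Spin}_N$ is a homotopy equivalence;
- $\mathcal Y_n(q)=\mathcal L_n(q)$ if $q$ is not central;
- every component of $\mathcal L_n(q)$ is simply connected.

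In [GS2], $\mathcal Y_n$ is defined by the presence in the itinerary of a permutation $\sigma$ that is not parity alternating. The two definitions agree, because $\mu_j$ vanishes at the letter $\sigma$ to order $\sum_{i\le j}(\sigma(i)-i)$ [GS0].

**(F4)** [Sa] We have
$$\mathcal L_2(-1)\simeq\Omega S^3\vee S^0\vee S^4\vee S^8\vee\cdots,\qquad \mathcal L_2(1)\simeq\Omega S^3\vee S^2\vee S^6\vee\cdots.$$
This is Theorem A for $n=2$.

We also use a standard consequence of piecewise linear approximation.

**Approximation principle.** *Suppose a convex subset $C$ of a locally convex space is included continuously and densely in a convex subset $\widehat C$ of a normed space. Then $O\cap C\to O$ is a weak equivalence for every relatively open $O\subset\widehat C$.*

### The semigroup

For a smooth curve $\gamma:[0,T]\to\mathbb R^N$, write $W=(\gamma,\dots,\gamma^{(n)})$. Let $\tau_j$ be the leading principal minors of $W$, with $\tau_0=1$. Let $\mathcal M_N$ be the space of smooth locally convex curves, of any duration $T>0$, whose components $\gamma_1,\dots,\gamma_N$ satisfy
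$$W(0)=I,\qquad \gamma_k^{(l)}(0)=\gamma_k^{(l)}(T)=0\quad\text{for }l\ge k.\tag{1}$$

In particular $W(T)$ is lower triangular. Define the product $\gamma\delta$ to be $\gamma$ followed by $W_\gamma(T)\delta$. This makes $\mathcal M_N$ a topological semigroup. The polynomial curve $(t^k/k!)_{0\le k\le n}$ is a homotopy unit, since its duration can be shrunk.

The *class* of $\gamma$ is the element $q\in Q_N$ such that its final frame lies in $\mathcal U_q$. Class is multiplicative. We write $\mathcal M_N(q)$ for the curves of class $q$.

Let $\mathcal I_N\subset\mathcal M_N$ consist of the curves along which some $\tau_{j-1}\tau_{j+1}$ takes a negative value. It is a two-sided ideal, because a lower triangular matrix multiplies each $\tau_j$ by a constant.

**Lemma 2.1.** *The pairs $(\mathcal M_N(q),\mathcal I_N(q))$ and $(\mathcal L_n(\eta q\eta),\mathcal Y_n(\eta q\eta))$ are weakly equivalent, compatibly with the Frenet maps.*

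Note that $\eta q\eta$ is central exactly when $q$ is, and then it equals $qc_N$.

*Proof.* Where all $\tau_j$ are nonzero, factor $W=LU$ with $L\in\mathrm{Lo}$ and $U$ upper triangular. Then $\gamma$ is $\tau_1$ times the first column of $L$, and
$$L^{-1}L'=\sum_j a_jE_{j+1,j},\qquad a_j=\tau_{j-1}\tau_{j+1}/\tau_j^2.$$
So the nonvanishing functions $\tau_1,a_1,\dots,a_n$ are free coordinates for such an arc modulo $\mathrm{Lo}$.

Condition (1) says that $L(0)=I$, that these functions equal $1$ at $t=0$, and that all their derivatives vanish at both ends. On a compact family we can impose this by linear interpolation near the ends, adjusting the rest of the curve by an element of $\mathrm{Lo}$. The deformation preserves (1) where it already holds.

Thus $\mathcal M_N(q)$ is weakly equivalent to the space of all smooth locally convex curves whose frame runs from $1$ to $\mathcal U_q$. Such a curve is determined by $|\gamma|$ and the $\kappa_j$, and the endpoint condition is open. By the approximation principle we may pass to the corresponding Hilbert manifold $\mathcal E$ of frame paths.

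Now identify $\mathcal L_n(\eta q\eta)$ with the space of paths from $\eta^{-1}$ to $q\eta$. Let $\mathcal L^\delta$ be the open subset of paths whose two end arcs of duration $\delta$ are strictly convex. These subsets exhaust the space as $\delta\to0$.

By (F2), $\mathcal L^\delta$ is the product of $\mathcal E$, $\mathrm{Lo}$ and two contractible spaces. The projection to $\mathcal E$ takes the middle arc and normalizes it by $\mathrm{Lo}$. Sliding the cut points shows that these projections commute up to homotopy with the inclusions among the $\mathcal L^\delta$. Hence all these inclusions are equivalences, and the lemma follows for $\mathcal M_N(q)$.

Each step respects the sign-change condition, so the same argument applies to the subspaces. ∎

Let $\mathcal P_N$ be the semigroup of all paths in $\mathrm{GL}_N^+$ from $I$ to a lower triangular matrix. Its components are indexed by $Q_N$, and each is equivalent to $\Omega\mathrm{Spin}_N$. The homomorphism $W:\mathcal M_N\to\mathcal P_N$ restricts to a weak equivalence on $\mathcal I_N$, by (F3). Hence
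$$H_*(\mathcal M_N)=H_*(\mathcal I_N)\oplus R_N,\qquad R_N:=\ker W_*\cong H_*(\mathcal M_N,\mathcal I_N).\tag{2}$$
Both summands are ideals in the Pontryagin ring, and
$$R_N(q)=0\quad\text{if }q\text{ is not central}.\tag{3}$$

Let $e\in H_0(\mathcal M_N)$ be the class of a point in the connected space $\mathcal I_N(1)$. For any homology class $\xi$, the product $e\xi$ comes from $\mathcal I_N$ and has the same image under $W_*$ as $\xi$. So multiplication by $e$ is the projection onto the first summand of (2), and $1-e$ is the unit of $R_N$.

Theorem A says that $R_N$ is free abelian, with a basis matching the monomials in degree and class.

## 3. Hyperplane sections

In this section $N\ge4$. The map
$$\iota:\mathcal M_{N-1}\to\mathcal M_N,\qquad \zeta\mapsto\Big(1,\int_0^t\zeta\Big),$$
is a homomorphism. It takes $\mathcal I_{N-1}$ into $\mathcal I_N$ and induces the block inclusion $Q_{N-1}\subset Q_N$. We represent $e$ by a curve in the image of $\iota$.

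The zeros of the first coordinate $\gamma_1$ are interior and have order at most $n$. For $\mathbf j=(j_1,\dots,j_r)$, let $S_{\mathbf j}\subset\mathcal M_N$ be the set where the successive zeros of $\gamma_1$ have orders $j_1,\dots,j_r$. Multiplication by $\iota(\mathcal M_{N-1})$ on either side preserves each $S_{\mathbf j}$.

Fix the duration $T$ and the zeros $t_1<\dots<t_r$. The resulting subspace $S\subset S_{\mathbf j}$ is a deformation retract, by reparametrization. Choose a smooth function $\omega$ that vanishes only at the $t_i$, equals $\pm(t-t_i)^{j_i+1}$ near $t_i$, equals $1$ near $0$, and equals $\pm1$ near $T$.

Let $\mathcal N$ be the space of smooth curves $\zeta:[0,T]\to\mathbb R^n$ such that:

- $\zeta$ satisfies the boundary conditions (1), in dimension $n$;
- its Wronskian is nonzero away from the $t_i$;
- the orders of vanishing at $t_i$ of functions in the span of its components are $\{0,\dots,n\}\setminus\{j_i\}$.

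**Lemma 3.1.** *Write $\gamma=(f,g)$ with $f=\gamma_1$. The map $\rho(\gamma)=\omega\cdot(g/f)'$ is a homotopy equivalence $S\to\mathcal N$.*

*Proof.* Away from the $t_i$, the Wronskian of $\gamma$ is $f^N$ times that of $(g/f)'$. At $t_i$, the Wronskian of $\gamma$ is nonzero exactly when the span of its components contains functions of all orders $0,\dots,n$. The operator $v\mapsto\omega(v/f)'$ kills $f$ and preserves every order other than $j_i$. So $\rho$ takes values in $\mathcal N$. In fact it takes values in the subspace $\mathcal N'$ where $\zeta/\omega$ has zero residue at every $t_i$.

Conversely, take $\zeta\in\mathcal N'$ and any $f$ with the prescribed zeros and boundary conditions. Put $g=f\int_0^t\zeta/\omega$, integrating the polar parts termwise. Then $g$ is smooth, and the same count of orders shows that $(f,g)\in S$. Thus $S$ is the product of $\mathcal N'$ with the convex set of possible $f$.

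It remains to retract $\mathcal N$ onto $\mathcal N'$. Put $j=j_i$. At $t_i$, the vectors $\zeta,\dots,\zeta^{(j-1)}$ are independent and $\zeta^{(j)}$ lies in their span. If $p=\sum_k p_k(t-t_i)^k$ with $p_0=1$, then the residue of $p\zeta/\omega$ is
$$\pm\sum_{k=0}^{j}p_k\,\frac{\zeta^{(j-k)}(t_i)}{(j-k)!}.$$
It vanishes for a unique $(p_1,\dots,p_j)$, which depends continuously on $\zeta$.

Let $\psi_i$ be the degree $j$ Taylor polynomial of $\log p$, multiplied by a fixed cutoff near $t_i$. Then $\zeta\mapsto\exp(s\sum_i\psi_i)\,\zeta$, for $0\le s\le1$, is the required deformation retraction. ∎

**Lemma 3.2.** *If some $j_i<n$, then $e$ acts as the identity on $H_*(S_{\mathbf j})$.*

*Proof.* The map $\rho$ turns left multiplication by $\iota(\delta)$ into left concatenation with $\delta$. So we work in $\mathcal N$.

At $t_i$, the vector $\zeta\wedge\dots\wedge\zeta^{(k-1)}$ vanishes to order $\max(k-j_i,0)$. Hence the Frenet frame of $\zeta$ extends smoothly across $t_i$. If $j_i<n$, the curvature $\kappa_{j_i}$ has a simple zero at $t_i$. The curvatures have no other zeros. Conversely, curvatures with these zeros give the prescribed orders of vanishing.

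Relax the boundary conditions as in Lemma 2.1 and apply the approximation principle. This replaces $\mathcal N$ by the space $\widehat{\mathcal N}$ of paths in $\mathrm{Spin}_n$ from $1$ to $\mathcal U$ whose curvatures are $L^1$ functions with the prescribed *weak* signs on each interval. We identify such spaces for different interval lengths by reparametrization.

Let $t_*=t_i$ be the first zero with $j=j_i<n$. Before $t_*$ all curvatures are nonnegative. Just after it, $\kappa_j$ is nonpositive. Consider the loop
$$\ell(\vartheta)=\exp(\vartheta\mathfrak a_j),\qquad0\le\vartheta\le4\pi.$$
Its $j$-th leading minor is $\cos\vartheta$ and its other leading minors are $1$. Since $n\ge3$, it lies in the $L^1$ version of the connected space $\mathcal I_{N-1}(1)$. So $e$ acts on $H_*(\widehat{\mathcal N})$ by prefixing $\ell$.

Because $\ell$ is closed, its block of curvatures can be slid from time $0$ to time $t_*$ without changing the endpoint. Thus $e$ also acts by inserting $\ell$ just before $t_*$.

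Follow this map by insertion of $\vartheta\mapsto\exp(-\vartheta\mathfrak a_j)$, $0\le\vartheta\le4\pi$, just after $t_*$. The signs permit this. Now scale the curvatures of both inserted blocks by $s\in[0,1]$. The two blocks cancel for every $s$, so the endpoint stays fixed. The composite is therefore homotopic to insertion of a pause, and hence to the identity.

So $e$ acts injectively. Being idempotent, it acts as the identity. ∎

Write $\Sigma_r$ for the stratum with exactly $r$ zeros, all of order $n$. For this stratum, $\mathcal N$ is $\mathcal M_{N-1}$ with fixed duration. Lemma 3.1 gives equivalences
$$\rho_r:\Sigma_r\to\mathcal M_{N-1},\qquad \rho_0\iota\simeq\mathrm{id}.$$

These respect the products $\Sigma_r\times\Sigma_{r'}\to\Sigma_{r+r'}$ up to homotopy. To see this, write $W_\gamma(T)=\begin{pmatrix}\beta&0\\ *&B\end{pmatrix}$ and concatenate the two functions $\omega$. On the second segment, $\rho(\gamma\delta)$ equals $\omega(T)\beta^{-1}B\,\rho(\delta)$. The matrix $\omega(T)\beta^{-1}B$ is exactly the final Wronski matrix of $\rho(\gamma)$.

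Let $u_N\in Q_N$ be the class of the component of $\Sigma_1$ corresponding to the unit of $\pi_0\mathcal M_{N-1}$. By multiplicativity, if $\rho_r(\gamma)$ has class $\bar q$, then $\gamma$ has class $u_N^r\bar q$. We claim that
$$u_N=c_Nc_{N-1}^{-1}.\tag{4}$$

Take $\gamma=f\cdot(s^k/k!)_{0\le k\le n}$. Here $s'>0$, the function $s$ has one simple pole, $s=t$ near $0$, and $s=t-T$ near $T$. The function $f$ vanishes only at the pole, to order $n$, and satisfies the boundary conditions. Up to reparametrization and positive rescaling, this is the convex curve defining $c_N$. It lies in $\Sigma_1$, and $\rho(\gamma)=\omega s'\cdot(s^k/k!)_{0\le k<n}$ is a curve of the same kind in one dimension less. So $c_N=u_Nc_{N-1}$, which is (4).

For even $N$, (4) says that $u_N$ is the element $u$ of the introduction. For $N=2m+1$, it says that $u_N$ lies over $\operatorname{diag}(1,-1,\dots,-1)$, and therefore $u_N^2=(-1)^m$.

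Let $\mathcal F_p$ be the union of the strata with $\sum j_i\le p$. It is open by Rolle's theorem, and $\mathcal F_p\mathcal F_{p'}\subset\mathcal F_{p+p'}$. Below, $[d]$ raises degrees by $d$.

**Proposition 3.3.** *We have*
$$(1-e)H_*(\mathcal F_p,\mathcal F_{p-1})\cong\begin{cases}R_{N-1}[r(n-1)]&\text{if }p=rn,\\0&\text{if }n\nmid p.\end{cases}$$
*These isomorphisms respect products up to sign. The summand $R_{N-1}(\bar q)$ lies in class $u_N^r\bar q$.*

*Proof.* Build $\mathcal F_p$ from $\mathcal F_{p-1}$ by adding the finitely many strata with $\sum j_i=p$, in order of decreasing $r$. Each intermediate set is open, and the newly added stratum is closed in it.

Near $S_{\mathbf j}$, let $t_i$ denote the nearby simple zero of $\gamma_1^{(j_i-1)}$. The stratum is cut out by the functions
$$\gamma_1^{(k)}(t_i),\qquad 0\le k\le j_i-2.$$
Their values can be varied freely by adding cut-off polynomials to $\gamma_1$. So $S_{\mathbf j}$ is a co-oriented, locally flat submanifold of codimension $\sum(j_i-1)$.

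By the Thom isomorphism, the relative homology at each step is $H_*(S_{\mathbf j})$ shifted by this codimension. Under multiplication the defining functions are concatenated, up to nonzero scalar factors. Hence the Thom isomorphisms commute with $e$ and respect products up to sign.

By Lemma 3.2, applying $1-e$ kills every step except that of $\Sigma_r$. This step occurs only for $p=rn$, and it is the last one. The equivalence $\rho_r$ finishes the proof. ∎

## 4. Proofs of A, B and D

**Proof of Theorem A.** We use induction on $N$, starting from (F4).

*Suppose $N\ge4$ is even.* Then $n-1$ is even, so all the groups in Proposition 3.3 are free and lie in even degrees. The spectral sequence of the filtration, which converges to $R_N$, degenerates.

Let $Y\in R_N(u_N)$ lift the unit of $R_{N-1}$ in the term $r=1$. It has degree $n-1$. By multiplicativity,
$$R_N=\bigoplus_{r\ge0}\iota_*(R_{N-1})\,Y^r,\tag{5}$$
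and each summand is a shifted copy of $R_{N-1}$. This proves the theorem for $N$. It also shows that right multiplication by $Y$ is injective on $R_N$, with cokernel $R_{N-1}$.

*Suppose $N=2m+1\ge5$.* Let $q=\pm1$. Choose a singular cycle on $\mathcal M_{N-1}$ representing the class $Y\in R_{N-1}(u_{N-1})$ just constructed. Right multiplication by its image under $\iota$ is a filtered chain map
$$C_*\big(\mathcal M_N(qu_{N-1}^{-1})\big)[N-3]\longrightarrow C_*\big(\mathcal M_N(q)\big).$$
Let $D$ be its filtered mapping cone. Left and right multiplication commute, so $H_0(\mathcal M_{N-1})$ acts on the spectral sequence of $D$. We may therefore apply the idempotent $1-e$.

The element $u_{N-1}$ lies over $\operatorname{diag}(1,-1,\dots,-1)$, so it is not central in $Q_N$. By (3),
$$(1-e)H_*(D)=R_N(q).$$
By Proposition 3.3 and (5), the only nonzero terms of the first page are
$$(R_{N-1}/R_{N-1}Y)(u_N^{-r}q)\,[r(n-1)],\qquad r\ge0.$$

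Here $R_{N-1}/R_{N-1}Y\cong R_{N-2}$ is free, lies in even degrees, and lives only in the classes $\pm1$. Since $u_N^r=\pm1$ only for even $r$, the terms with odd $r$ vanish. The remaining terms lie in even degrees, so the spectral sequence degenerates. Writing $r=2k$ and using $u_N^2=(-1)^m$, we get
$$R_N(q)\cong\bigoplus_{k\ge0}R_{N-2}\big((-1)^{mk}q\big)\,[k(4m-2)].$$
This adjoins the variable $X_m$ and completes the induction.

The components are simply connected and have free homology of finite type in even degrees. So they have CW models with only even cells. ∎

**Proof of Corollary B.** By [SS] and (F3), it suffices to compare the central spaces with each other and with $\Omega\mathrm{Spin}_N$.

The lowest degrees of monomials of classes $1$ and $-1$ are $0$ and $2$. For odd $n$, the lowest degrees for the classes $u$ and $-u$ are $n-1$ and $n+1$. So no central space has the Betti numbers of $\Omega\mathrm{Spin}_N$. The central spaces have pairwise different Betti numbers, except possibly for the classes $-1$ and $u$ when $n=3$. Those two spaces are homotopy equivalent by [AGS], hence homeomorphic by (F1).

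For end frames in $\mathrm{SO}_N$, take the unions over the two lifts. The types are $\Omega\mathrm{SO}_N$, $\mathcal L_n(I)$ and, for odd $n$, $\mathcal L_n(-I)$. Their Betti numbers differ. ∎

**Proof of Theorem D.** Put $q=zc_N^{-1}$. The spaces $\mathcal M_N(u)$ and $\mathcal I_N(u)$ are connected and simply connected, and their relative homology begins in degree $n-1$. By the relative Hurewicz theorem, $Y$ is represented by a map
$$f:(D^{n-1},\partial D^{n-1})\to(\mathcal M_N,\mathcal I_N).$$
For each $r$ with $qu^{-r}=\pm1$, consider
$$\mathcal M_{N-1}(qu^{-r})\times(D^{n-1})^r\to\mathcal M_N(q),\qquad(\zeta,p_1,\dots,p_r)\mapsto\iota(\zeta)f(p_1)\cdots f(p_r).$$
Since $\mathcal I_N$ is an ideal, the image lies in $\mathcal I_N(q)$ whenever $\zeta\in\mathcal I_{N-1}$ or some $p_i$ is a boundary point.

Attach these products to $\mathcal I_N(q)$ along those subspaces. By (5), the homotopy pushout maps to $\mathcal M_N(q)$ by a homology isomorphism. Its components are simply connected, because each pair $(\mathcal M_{N-1}(\pm1),\mathcal I_{N-1}(\pm1))$ has a relative CW model with only even cells. So the map is a weak equivalence.

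Identify $\mathcal I_N(q)$ with $\Omega\mathrm{Spin}_N$ through $W$. Contracting the discs inside $\mathcal P_N$ turns each attaching map into the projection followed by the Frenet map. Finally, $\mathcal M_{N-1}(qu^{-r})\simeq\mathcal L_{n-1}(zu^{-r-1})$ by Lemma 2.1 and (4). ∎

## 5. The cells of $\Theta_{N,K}$

In Sections 5 and 6, $N=2m+1$ and $\Theta=\Theta_{N,K}$.

Regard $\mathbb F=\mathbb C((t))$ as a vector space over $\mathbb C((x))$, with the symmetric form $\frac1N\operatorname{Tr}(fg)$. Duality of lattices for this form agrees with duality for the residue pairing. The self-dual lattices form the affine Grassmannian $\mathrm{Gr}\simeq\Omega\mathrm{SO}_N$.

Let $G^+$ be the group of isometries $v$ with $v(t^i)=t^i+\text{higher terms}$. The Schubert cells of $\mathrm{Gr}$ are the $G^+$-orbits of the lattices
$$\Lambda_b=\bigoplus_{i=-m}^m t^{b_i}\,\mathbb C[[x]],\qquad b_{-m}<\dots<b_m,\quad b_{-i}=-b_i,$$
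where the $b_i$ are distinct modulo $N$. Put $C_b=\Theta\cap G^+\Lambda_b$.

Rescaling $t$ preserves $\Theta$ and contracts each Schubert cell to $\Lambda_b$. So $C_b\neq\emptyset$ exactly when $y\Lambda_b\subset\Lambda_b$. In that case
$$b_{i+1}-b_i\le K,\tag{6}$$
since otherwise the residues of $b_{-m},\dots,b_i$ would be stable under adding $K$. In particular, there are finitely many nonempty $C_b$.

The next lemma follows the method of [GKM].

**Lemma 5.1.** *A nonempty $C_b$ is an affine space of dimension*
$$d(b)=\sum_{i=1}^m\Big(\sum_{|j|<i}\#\{k\ge1:0<b_i-b_j-kN\le K\}-\#\{k\ge1:2b_i-kN>K\}\Big).$$

*Proof.* Let $\mathfrak k$ and $\mathfrak p$ be the skew-adjoint and self-adjoint endomorphisms of $\mathbb F$, graded by degree in $t$. A subscript $b$ denotes those preserving $\Lambda_b$. The formula
$$v\mapsto v^{-1}yv-y\in(\mathfrak p/\mathfrak p_b)_{>K}$$
defines a section of a vector bundle on $G^+\Lambda_b$ with zero set $C_b$. Its differential at $\Lambda_b$ is
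$$\operatorname{ad}y:(\mathfrak k/\mathfrak k_b)_{>0}\to(\mathfrak p/\mathfrak p_b)_{>K}.$$

This map is onto. Indeed, $y$ generates the field $\mathbb F$, so its centralizer is $\mathbb F\subset\mathfrak p$. Hence the part of $[y,\mathfrak k]$ in degree $l$ is the hyperplane $\operatorname{tr}(t^{-l}A)=0$. For $l>0$, let $A$ send $t^{b_m}$ to $t^{b_m+l}$ and kill the other basis vectors. It preserves $\Lambda_b$, because $b_m$ is maximal. So $A+A^*$ is an element of $\mathfrak p_b$ outside that hyperplane.

Thus $C_b$ is smooth at $\Lambda_b$. The contracting action makes it smooth everywhere, and an affine space by Białynicki-Birula's theorem.

Endomorphisms modulo those preserving $\Lambda_b$ have the basis $x^{-k}E_{ij}$, $k\ge1$, of degrees $b_i-b_j-kN$. Also $E_{ij}^*=E_{-j,-i}$. So in positive degree, pairs with $|j|<i$ contribute once to each of $\mathfrak k$ and $\mathfrak p$, while pairs $(i,-i)$ contribute only to $\mathfrak p$. Subtracting dimensions gives the formula. ∎

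Order the $C_b$ by the dimension of their Schubert cells. This filters $\Theta$ by closed subvarieties whose successive differences are affine spaces. So $\Theta$ has the homotopy type of a CW complex with one cell of dimension $2d(b)$ for each nonempty $C_b$. Its homology is free and its components are simply connected.

**Lemma 5.2.** *Fix $k$. For large $K$, the cells with $d(b)\le k$ are exactly the following:*

1. *the Schubert cells of $\mathrm{Gr}$ of dimension at most $k$;*
2. *one cell for each monomial $X_1^{\nu_1}\cdots X_m^{\nu_m}$ of degree at most $2k$, given by $b_i-b_{i-1}=K-N\nu_{m+1-i}$ for $1\le i\le m$. Its dimension is $\sum_l(2l-1)\nu_l$.*

*Proof.* We have $d(b)=\frac KN\varphi(b/K)+O(1)$, with error bounded in terms of $N$, where
$$\varphi(\beta)=\sum_{i=1}^m\Big(\sum_{|j|<i}\min(\beta_i-\beta_j,1)-\max(2\beta_i-1,0)\Big).$$
By (6), the gaps $\beta_i-\beta_{i-1}$, $1\le i\le m$, range in the cube $[0,1]^m$. The function $\varphi$ is concave on this cube.

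At a vertex, the $\beta_i$ are integers. If $\beta_i=0$, the $i$-th summand vanishes. If $\beta_i>0$, the $\beta_j$ with $|j|<i$ take all $2\beta_i-1$ integer values strictly between $-\beta_i$ and $\beta_i$, so the summand is nonnegative.

If $\beta_m>0$, the $m$-th summand vanishes only when each of those values is taken once and $-\beta_m$ is not taken. By symmetry this forces $\beta_j=j$ for all $j$. So $\varphi$ is positive at every vertex except the two opposite vertices $\beta=0$ and $\beta_j=j$. It is also positive at the centre, where the $i$-th summand is $i-\frac12$.

Every point of the cube is a convex combination of the centre and the vertices of one facet. Each facet contains only one of the two exceptional vertices. By concavity, $\varphi$ is at least a positive constant times the distance to these two vertices. Therefore $d(b)\le k$ implies that either all $b_i=O(1)$ or all $b_i=iK+O(1)$, with bounds depending only on $k$ and $N$.

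In the first case, the whole Schubert cell lies in $\Theta$ for large $K$.

In the second case, define the cyclic permutation $\pi$ by $b_{\pi(i)}\equiv b_i+K\pmod N$. The condition $y\Lambda_b\subset\Lambda_b$ says $b_{\pi(i)}\le b_i+K$, so $\pi(i)\le i+1$ for large $K$. Since $\pi$ is a single cycle, $\pi(i)=i+1$ for $i<m$. Thus the gaps have the stated form, with $\nu_l\ge0$. Conversely, every bounded $\nu$ gives a point of $\Theta$ for large $K$.

For $\nu=0$, the positive and negative parts of the $i$-th summand of $d(b)$ both count the positive multiples of $N$ below $(2i-1)K$. So $d(b)=0$.

Now increase $\nu_l$ by one. This lowers the top $l$ of the $b_i$ by $N$, so each of the corresponding $l$ negative counts drops by $2$. Exactly one positive count with $j=i-1$ drops by $1$. The counts with $j\le i-2$ do not change, because there $b_i-b_j>K$ and the count depends only on residues. So $d(b)$ increases by $2l-1$. ∎

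By Theorem A, it follows that $\Theta$ and $\mathcal L_n(I)$ have the same Betti numbers in any fixed range of degrees once $K$ is large. We now construct a map between them.

## 6. Theta characteristics and real polygons

Put $M=N+K$. For $\Bbbk=\mathbb R$ or $\mathbb C$, let $P_M(\Bbbk)$ be the space of $M$-periodic sequences $(v_i)$ in $\Bbbk^N$ with $\det(v_i,\dots,v_{i+n})=1$ for all $i$, modulo $\mathrm{SL}_N(\Bbbk)$. We may normalize $v_0,\dots,v_n$ to be the standard basis. So $P_M(\mathbb R)$ is the fixed set of conjugation on $P_M(\mathbb C)$.

Since $\gcd(M,N)=1$, the map $(s_i)\mapsto(s_i\cdots s_{i+n})$ is bijective on $\mathbb R_{>0}^M$. On $(\mathbb C^*)^M$ it is onto, and its kernel consists of the constant $N$-th roots of unity. Hence $P_M(\mathbb C)$ is the space of projective equivalence classes of closed $M$-gons in $\mathbb{CP}^n$ whose $N$ consecutive vertices are always independent.

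**Theorem 6.1.** *For $N$ odd and $K$ coprime to $N$, there is a homotopy equivalence $P_{N+K}(\mathbb R)\simeq\Theta_{N,K}$.*

Several ingredients have precedents. Convex polygons were related to polynomial Higgs fields in [DW]. Moduli of Higgs bundles with these spectral curves were studied in [FN, BBMY]. The description of Stokes data by polygons is also known; see [Fr].

### The correspondence we use

Let $\mu_N$ now denote the group of $N$-th roots of unity. Let $w$ be a coordinate on $\mathbb P^1$, and put $p_\zeta=\frac NM\zeta w^M$ for $\zeta\in\mu_N$. Consider rank $N$, degree zero objects on $\mathbb P^1$ with a pole only at $\infty$:

- $\mathcal H$ is the moduli space of stable Higgs bundles $(E,\theta)$ with $\theta=\operatorname{diag}(dp_\zeta)+\text{holomorphic}$ in some frame at $\infty$.
- $\mathcal S$ is the moduli space of irreducible connections with $\nabla=d+2\operatorname{diag}(dp_\zeta)+\text{holomorphic}$ in some frame at $\infty$.

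**(F5)** (Biquard–Boalch [BB]; see [Bo3, Theorem 5], with zero weights and residues.) There is a diffeomorphism $\mathcal H\to\mathcal S$. Over $\mathbb C$ it is given by $\nabla=D_h+\theta+\theta^{*h}$, where $D_h$ is the Chern connection of the adapted harmonic metric $h$. On either side, $h$ is unique up to a positive constant.

**(F6)** (Riemann–Hilbert–Birkhoff correspondence; see [Bo1, Bo2].) Filtering flat sections by growth at $\infty$ is an equivalence between connections and Stokes-filtered local systems. It identifies $\mathcal S$ homeomorphically with the space of irreducible Stokes-filtered local systems having the given exponents and trivial formal monodromy.

### Proof of Theorem 6.1

Call an object of $\mathcal H$ or $\mathcal S$ *cyclic* if the action of $\mu_N$ on $w$ lifts to it and acts trivially on the fibre at $0$. Such a lift is unique, since all automorphisms are scalars.

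By uniqueness of $h$, a lift preserves $h$ up to a constant. Evaluating at $w=0$ shows that this constant is $1$. So (F5) matches the cyclic objects on the two sides.

Let $d+A$ be the Chern connection in a unitary frame. The conjugate of $d+A+\theta+\bar\theta^T$ is $d-A^T+\theta^T+\bar\theta$. So (F5) also matches the duality $(E,\theta)\mapsto(E^*,\theta^T)$ with complex conjugation of Stokes data.

We compute the locus of cyclic objects fixed by this involution on each side.

*Step 1: the Stokes side is $P_M(\mathbb R)$.*

The flat sections over $\mathbb C$ form an $N$-dimensional space $V$. There are $2NM$ directions at $\infty$ in which two of the $\operatorname{Re}p_\zeta$ agree. In each sector between them, growth defines a complete flag in $V$. The Stokes condition says that successive crossings alternately change exactly the odd-dimensional and exactly the even-dimensional proper members of the flag.

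Let $\ell_i$, $i\in\mathbb Z/NM$, be the successive lines. Each $(k+1)$-dimensional member is the sum of two successive $k$-dimensional members, since it contains both and they are distinct. By induction, the members of the flags are the sums of consecutive $\ell_i$, and any $N$ consecutive lines are independent. Conversely, any such polygon defines Stokes filtrations.

The object is cyclic exactly when $\ell_{i+M}=\ell_i$. We check that every $M$-periodic polygon does give a point of $\mathcal S$.

Its Stokes data descend to the coordinate $x=w^N$. There the formal monodromy permutes the $N$ graded lines cyclically. It has determinant $1$, because the underlying local system is trivial. As $N$ is odd, its $N$-th power is the identity. This power is the formal monodromy in $w$.

The object is also irreducible. The group $\mu_N$ acts trivially on $V$, so it preserves every subobject, and it permutes the exponents transitively.

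So the cyclic locus is $P_M(\mathbb C)$, and its conjugation-fixed part is $P_M(\mathbb R)$.

*Step 2: the Higgs side is a family of theta characteristics.*

Let $\mathcal B$ be the affine space of polynomials
$$\chi=y^N-x^K+\sum_{Ni+Kj<NK-N-K}c_{ij}x^iy^j.$$
These are exactly the monic polynomials of degree $N$ in $y$ whose roots at $x=w^N$ are $\zeta w^K+O(w^{-N-1})$, $\zeta\in\mu_N$. Equivalently, $y\,dx-dp_\zeta$ is holomorphic at $w=\infty$.

Adding one smooth point $\infty$ to each curve $\chi=0$ gives a flat projective family of integral Gorenstein curves $C_\chi$. At $\infty$, a local coordinate is $1/t$, where $t^N=x$. The rank one torsion-free sheaves of Euler characteristic zero on these curves form a scheme projective over $\mathcal B$ [AK]. Let $\mathcal D$ be the closed subvariety of *theta characteristics*, the sheaves with $F\cong\mathcal Hom(F,\omega_{C_\chi})$.

We use the spectral correspondence [BNR]. Given any rank one torsion-free sheaf $F$ on $C_\chi$, put
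$$E|_{\mathbb C}=H^0(C_\chi\setminus\infty,F)\otimes_{\mathbb C[x]}\mathbb C[w],\qquad\theta=y\,dx.$$
For large $w$, the fibre $E_w$ is the sum of the fibres of $F$ at the points $t=\zeta w$. Extend each summand over $w=\infty$ by a local generator of $F((m+1)\infty)$. The result has the required polar part and a $\mu_N$-action that is trivial at $0$.

Conversely, such an equivariant Higgs bundle descends over $\mathbb C$ to a free $\mathbb C[x]$-module with an endomorphism $y$. Its characteristic polynomial lies in $\mathcal B$, and its eigenlines at $\infty$ recover the extension of $F$. So the construction is bijective on isomorphism classes.

Since $dx$ has a pole of order $2(m+1)$ at $\infty$, duality for the finite map $x$ shows that $\mathcal Hom(F,\omega_{C_\chi})$ corresponds to $(E^*,\theta^T)$. In particular, points of $\mathcal D$ give bundles of degree zero.

These Higgs bundles are stable. A nonzero $\mu_N$-invariant Higgs subsheaf has full rank, because $\mu_N$ permutes the eigenvalues transitively. Applying this to the maximal destabilizing subbundle, and then to the socle, shows that $(E,\theta)$ is polystable.

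A nonzero endomorphism that is a $\mu_N$-eigenvector has invariant kernel. It is therefore injective, and invertible because its determinant is constant. Evaluating at $0$ shows that its $\mu_N$-eigenvalue is $1$. So all endomorphisms are invariant, and all nonzero ones are invertible. A polystable object with this property is stable.

We thus have a continuous bijection from $\mathcal D$ to the cyclic self-dual locus of $\mathcal H$. It commutes with the characteristic polynomial, and $\mathcal D\to\mathcal B$ is proper, so it is a homeomorphism. By Step 1, $\mathcal D\cong P_M(\mathbb R)$.

*Step 3: $\mathcal D\simeq\Theta$.*

The scaling $(x,y)\mapsto(s^Nx,s^Ky)$ acts on $\mathcal D$ and contracts $\mathcal B$ to $\chi_0=y^N-x^K$. By properness, it pushes any compact subset of $\mathcal D$ into any neighbourhood of the fibre $\mathcal D_0$ over $\chi_0$. This fibre is preserved by the scaling, and it is a deformation retract of a neighbourhood. So $\mathcal D_0\subset\mathcal D$ is a homotopy equivalence.

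The curve $C_{\chi_0}$ is parametrized by $t$ and is smooth away from $t=0$. A lattice $\Lambda\in\Theta$ defines a theta characteristic on it: the sheaf of rational half-forms that are regular away from $0$ and whose expansions at $0$ lie in $\Lambda\sqrt{dx}$.

Conversely, let $F\in\mathcal D_0$. Its pairing $F\otimes F\to\omega_{C_{\chi_0}}$ is unique up to a scalar. The square of a nonzero rational section is a rational differential in $t$ with even order at every point other than $0$. Its total degree is $-2$, so it also has even order at $0$. It is therefore a square times $dx=Nt^{2m}dt$.

This embeds $F$ in $\mathbb C(t)\sqrt{dx}$, uniquely up to a scalar, and the completed stalk at $0$ is a point of $\Theta$. So $\Theta\to\mathcal D_0$ is a continuous bijection of compact Hausdorff spaces, hence a homeomorphism. ∎

## 7. Proofs of C and E

**Proof of Theorem C.** Let $\widetilde P_M$ be the space of real $M$-periodic sequences with all $\det(v_i,\dots,v_{i+n})>0$. By the remarks before Theorem 6.1,
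$$\widetilde P_M\cong\mathrm{SL}_N(\mathbb R)\times\mathbb R_{>0}^M\times P_M(\mathbb R).$$
So $\mathrm{SO}_N\backslash\widetilde P_M\simeq\Theta_{N,K}$.

Let $B$ be the cardinal B-spline of degree $n$. To $v\in\widetilde P_M$ assign the periodic curve
$$\gamma_v(t)=\sum_iv_i\,B(Mt-i).$$
On a knot interval, $\gamma_v$ depends only on $N$ consecutive vertices $v_i,\dots,v_{i+n}$. For $l\le n$, the derivative $\gamma_v^{(l)}$ is $M^l$ times a convex combination of their $l$-th differences. Two such differences differ by a combination of higher differences. So the Wronskian on this interval is
$$M^{n(n+1)/2}\det(v_i,\dots,v_{i+n})>0.$$
The Frenet frame of $\gamma_v$ is continuous, with positive piecewise continuous curvatures. Normalizing its initial value gives a map
$$\sigma_M:\mathrm{SO}_N\backslash\widetilde P_M\to\mathcal L_n(I).$$

By Theorem A, the homology of $\mathcal L_n(I)$ in degrees at most $k$ is finitely generated. By (F1), it is carried by a compact family of periodic $C^{n+1}$ locally convex curves $\gamma$.

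Sample each curve by $v_i=\gamma(i/M)$. As $M\to\infty$, the derivatives of $\gamma_v$ up to order $n$ converge to those of $\gamma$, uniformly over the family. So for large $M$, the samples lie in $\widetilde P_M$ and the linear homotopy from $\gamma$ to $\gamma_v$ stays locally convex. Thus $\sigma_M$ is onto in homology in degrees at most $k$.

By Theorem A and Lemma 5.2, in these degrees the source and target have free homology of the same finite rank. So $\sigma_M$ is an isomorphism in these degrees. All components on both sides are simply connected, so $\sigma_M$ is $k$-connected by Whitehead's theorem. ∎

**Proof of Theorem E.** We use rational coefficients. Let $L$ be the non-convex component of $\mathcal L_n(c_N)$. By Theorem A, $H^2(L)$ is one-dimensional and is pulled back from $\Omega\mathrm{Spin}_N$. Let $\lambda$ be a generator.

If $L\simeq\Omega\mathrm{Spin}_N\vee Z$, then $H^2(Z)=0$. The cap product $\lambda\cap:H_6(L)\to H_4(L)$ would then have rank at most $b_4(\Omega\mathrm{Spin}_N)$. We show that its rank is larger.

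The cohomology of $\Omega\mathrm{Spin}_N$ is a polynomial ring, so cap product with $\lambda$ is onto in its homology. Cap product with $\lambda$ also respects the splitting (2). So our claim is equivalent to saying that $\lambda\cap$ is nonzero on $R_N(1)$ in degree $6$.

*Suppose $n\ge4$ is even.* Take $K$ large and work in $\Theta$. Put
$$\delta(\Lambda)=\dim\Lambda/(\Lambda\cap t^{-m}\mathbb C[[t]]).$$
The sublevel sets of $\delta$ are closed. On $C_b$ it has the constant value $\sum_{i>0}\lceil(b_i-m)/N\rceil$.

By (6), $b_i\le iK$ for $i>0$. So the maximum $\delta_0$ of $\delta$ is attained at $b_i=iK$, and $\delta\ge\delta_0-2$ forces $b_i=iK+O(1)$. For such cells, the proof of Lemma 5.2 gives $\delta=\delta_0-\sum_l l\nu_l$.

Hence the level $\delta=\delta_0-2$ consists of exactly two cells: the cell $C'$ of $X_2$, of complex dimension $3$, and the cell $C''$ of $X_1^2$, of complex dimension $2$. Let $\Theta'=\{\delta<\delta_0-2\}$.

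We show that $\overline{C'}$ meets $C''$. The elements $y^i$, $|i|\le m$, form a basis of $\mathbb F$ in which $y^i$ is dual to $y^{-i}$. Identify $\bigoplus_{i=-m}^{-1}\mathbb C[[x]]y^i$ with $\mathbb C[[x]][y]/(y^m)$ by sending $y^{-m}$ to $1$. For an ideal $J$ of colength $2$ in this ring, let $J^\vee$ be the dual lattice in the span of $y,\dots,y^m$. Put
$$\Lambda_J=J\oplus\mathbb C[[x]]\oplus J^\vee.$$
This lattice is self-dual. It is stable under $y$ once $K\ge4$, because $y^{m+1}=x^Ky^{-m}$ and $x^2\in J$.

Take $J_s=(x+sy)+(x,y)^2$. Reading off lowest exponents of $t$ shows that $\Lambda_{J_s}\in C'$ for every $s\in\mathbb C$. As $s\to\infty$, the ideal tends to $(y,x^2)$, whose lattice lies in $C''$.

Embed $\Theta$ in a finite Grassmannian, and let $\lambda'$ be the Plücker class. The Plücker coordinate indexed by $C'$ vanishes on $\overline{C'}$ exactly along its boundary. So this boundary has pure complex dimension $2$. It lies in $C''\cup\Theta'$ and meets $C''$, so it has $\overline{C''}$ as a component. Therefore
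$$\lambda'\cap[\overline{C'}]\equiv a\,[\overline{C''}]\pmod{H_4(\Theta')},\qquad a>0.$$

For large $K$, all Schubert cells of dimension at most $3$ lie in $\Theta'$. Cap product with $\lambda'$ maps the classes of the three-dimensional ones onto the span of the two-dimensional ones. So the total rank of $\lambda'\cap:H_6(\Theta)\to H_4(\Theta)$ exceeds $2b_4(\Omega\mathrm{Spin}_N)$.

By Theorem C, the same holds for $\mathcal L_n(I)$, which has two non-contractible components. By Theorem A, $L$ is the only component with $b_4>b_4(\Omega\mathrm{Spin}_N)$. So the excess rank occurs on $L$, where $\lambda'$ is a multiple of $\lambda$.

*Suppose $n\ge5$ is odd.* By (5), the map $\iota_*:R_{N-1}(1)\to R_N(1)$ is injective. The generator of $H^2(\Omega\mathrm{Spin}_N)$ restricts to a generator of $H^2(\Omega\mathrm{Spin}_{N-1})$. So the nonzero cap product on $R_{N-1}(1)$ gives one on $R_N(1)$. ∎
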